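\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Minimizers asymptotic to the Simons cone in $\R^4$]{Global minimizers asymptotic to the Simons cone in $\R^4$, and questions of Bangert and De Giorgi}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bangert asked in 1989 whether a minimizer of a periodic variational problem in $\R^n$ must be ordered with respect to its integer translates if its graph lies at bounded distance from a hyperplane. Counterexamples were known for $n\ge 8$.

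We give a counterexample for every $n\geq 4$, with a smooth Lagrangian that does not depend on $x$, and we show that there is none of this kind for $n\le 3$. We also prove that an anisotropic Allen--Cahn equation has a global minimizer in $\R^4$, and a monotone solution in $\R^5$, which are not one-dimensional. Hence the anisotropic version of the conjecture of De Giorgi is false for $n\ge5$.

The minimizers in $\R^4$ are asymptotic to the Simons cone. They are trapped by barriers which are a nonlinear form of the test functions used by Cabr\'e and Terra for saddle-shaped solutions.
\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this article is the phase transition equation
\begin{equation}\label{eq}
\dv DF(\nabla u)=W'(u)\quad\text{in }\R^n,
\end{equation}
where $F$ is uniformly convex and $W$ is a double-well potential. Its Lagrangian is $F(p)+W(u)$. A \emph{global minimizer} of a Lagrangian is a function whose energy cannot be lowered by a compactly supported perturbation. We look for the first dimension in which a bounded global minimizer can fail to be 1D, that is, to be of the form $v(e\cdot x)$.

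The model case is the Allen--Cahn equation $\Delta u=u^3-u$. De Giorgi conjectured that its bounded solutions with $\partial_{x_n}u>0$ are 1D if $n\le8$. This was proved for $n=2$ in \cite{GG}, for $n=3$ in \cite{AC}, and under the assumption that $u\to\pm1$ as $x_n\to\pm\infty$ in \cite{S}. The recent preprints \cite{CFFFS,LLW} treat $n=4$, and a proof up to $n=8$ is announced in \cite{OA}. For $n\ge9$ there are counterexamples \cite{dPKW}. For minimizers the threshold is one unit lower.

\begin{theorem}[Savin \cite{S}; Liu--Wang--Wei \cite{LWW}]\label{known1}
Every global minimizer of the Allen--Cahn equation with $|u|\le1$ is 1D if $n\le7$. This is false if $n\ge8$.
\end{theorem}

A related problem arose in the theory of Moser \cite{M} and Bangert \cite{B}, which extends Aubry--Mather theory to partial differential equations. There, $L(x,u,p)$ is a smooth Lagrangian, $1$-periodic in $x_1,\dots,x_n$ and in $u$, with
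\begin{equation}\label{Moser}
\begin{gathered}
\Lambda^{-1}I\le L_{pp}\le\Lambda I,\qquad |L_{pu}|+|L_{px}|\le\Lambda(1+|p|),\\
|L_{uu}|+|L_{ux}|+|L_{xx}|\le\Lambda(1+|p|^2).
\end{gathered}
\end{equation}

\begin{definition}
{\rm A function $u:\R^n\to\R$ is \emph{without self-intersections} if, for all $k\in\Z^n$ and $j\in\Z$, the function $u(\cdot+k)+j-u$ does not change sign.}
\end{definition}

Moser proved that for each global minimizer without self-intersections there is $\alpha\in\R^n$ such that $u-\alpha\cdot x$ is bounded. Bangert classified these minimizers and asked for the converse; see also \cite{JV}.

\medskip
\noindent\textbf{Question 1} (Bangert \cite{B})\textbf{.} Let $u$ be a global minimizer of $L$ with $u-\alpha\cdot x$ bounded. Is $u$ without self-intersections?

\begin{theorem}[Bangert \cite{B}; Farina--Valdinoci \cite{FV}]\label{known2}
The answer is affirmative if $\alpha_1,\dots,\alpha_n,1$ are rationally independent. For $L=\frac12|p|^2+W(u)$, it is also affirmative if $n\le3$ or $\alpha\ne0$.
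\end{theorem}

After a periodic extension of the potential, the examples of \cite{dPKW,LWW} give a negative answer for $n\ge8$. To our knowledge, no counterexample was known in a lower dimension.

The second question concerns the anisotropic Allen--Cahn equation. This is \eqref{eq} with $F=\frac12H^2$, where $H$ is a smooth and uniformly convex norm.

\medskip
\noindent\textbf{Question 2.} Do Savin's theorem and the conjecture of De Giorgi hold for the anisotropic Allen--Cahn equation?
\medskip

Rigidity results for this equation can be found in \cite{CFV,SV}. In particular, the results of Savin and Valdinoci \cite{SV} imply that global minimizers with $|u|\le 1$ are 1D for $n\le3$. For sharp interfaces more is known. Write $x=(x^1,x^2)\in\R^2\times\R^2$, $s=|x^1|$ and $t=|x^2|$. Morgan \cite{Mo} showed that the Simons cone $\{s=t\}\subset\R^4$ minimizes an anisotropic perimeter. Mooney and Yang \cite{MY1,MY2} gave a proof by foliation, and constructed nonflat entire anisotropic minimal graphs in $\R^5$. These results do not by themselves produce entire solutions of \eqref{eq} that are not 1D. A minimizer in a large ball may be close to the cone at the scale of the ball and still look planar at unit scale around every point.

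Our main result answers Question~1 for $n\geq4$, and in all dimensions for Lagrangians independent of $x$.

\begin{theorem}\label{thB}
{\rm (a)} For every $n\ge4$ there is a smooth Lagrangian of the form $L=F(p)+1+\cos2\pi u$, satisfying \eqref{Moser}, which has a bounded global minimizer with self-intersections.

{\rm (b)} Let $L=L(u,p)$ be smooth, $1$-periodic in $u$, and satisfy \eqref{Moser}. Let $u$ be a global minimizer with $u-\alpha\cdot x$ bounded. If $n\le3$ or $\alpha\neq0$, then $u$ is without self-intersections.
\end{theorem}

Part (b) adapts known arguments and shows that the dimension in (a) is optimal in this class. To describe the examples, assume that
\begin{equation}\label{W}
W\in C^\infty(\R)\text{ is even},\quad W\ge0=W(1),\quad W''(1)>0,\quad W'<0\text{ in }(0,1).
\end{equation}
Both $(1-u^2)^2/4$ and $1+\cos\pi u$ qualify. For $p=(p^1,p^2,p^3)\in\R^2\times\R^2\times\R^{n-4}$ let
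\begin{equation}\label{H}
H(p)=\big(|p^1|^{10}+|p^2|^{10}+|p^3|^{10}\big)^{1/10}+\kappa|p|,
\end{equation}
where $\kappa>0$ is a small absolute constant. Since $\frac12H^2$ is not $C^2$ at the origin, we also consider
$$F_\mu=\tfrac12H^2*\eta_\mu-(\tfrac12H^2*\eta_\mu)(0),$$
where $\eta_\mu$ is a radial mollifier supported in $B_\mu$. The next two theorems give a negative answer to Question~2.

\begin{theorem}\label{thmin}
Let $n\ge4$ and let $W$ satisfy \eqref{W}. Let $F=\frac12H^2$, or $F=F_\mu$ with $\mu$ small depending on $n$ and $W$. Then \eqref{eq} has a global minimizer $u=u(x^1,x^2)$, with $|u|<1$, such that
\begin{equation}\label{asym}
u-U_0(s-t)\to0\quad\text{uniformly as }s+t\to\infty .
\end{equation}
Here $U_0$ is the odd increasing function with limits $\pm1$ for which $U_0(x_1-x_3)$ solves \eqref{eq}. In particular, $u$ is not 1D.
\end{theorem}

\begin{theorem}\label{thmon}
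Let $n\ge5$, and let $F$ and $W$ be as in Theorem~\ref{thmin}. Then \eqref{eq} has a smooth solution with $|u|<1$ and $\partial_{x_5}u>0$ in $\R^n$ which is not 1D. This solution is a global minimizer.
\end{theorem}

The starting point is the analysis by Cabr\'e and Terra \cite{CT1,CT} of saddle-shaped solutions of the Allen--Cahn equation in $\R^{2m}$. They use the coordinates $y=(s+t)/\sqrt2$ along the Simons cone and $z=(s-t)/\sqrt2$ across it, and test the second variation with $\eta(y)u_z$. At infinity this leaves the form
$$\int_0^\infty\Big(\eta'^2-\frac{2(m-1)}{y^2}\eta^2\Big)y^{2m-2}\,dy .$$
Hardy's inequality then shows that saddle-shaped solutions are unstable for $m=2,3$. For $m\ge4$, their minimality has recently been established in \cite{LS}.

If the gradient is measured by $(|p^1|^q+|p^2|^q)^{1/q}$, the same computation formally puts a factor $q-1$ in front of $\eta'^2$. For $m=2$ the Hardy constant is $1/4$, so the form is positive when $q>9$. This explains the exponent in \eqref{H}. The function $\eta(y)u_z$ describes an infinitesimal displacement of the interface. We replace it by a finite displacement of size $y^{-1/2}$, the critical profile in Hardy's inequality. The displaced interface has anisotropic mean curvature of one sign and of size $|x|^{-5/2}$. Passing to a diffuse interface creates errors of sizes $|x|^{-1}$, $|x|^{-2}$ and $|x|^{-3}$. The first two can be removed by correctors and the third is harmless. This gives a family of supersolutions that sweeps out the space.

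We borrow several other ideas. The stabilizing effect of anisotropy comes from \cite{Mo,MY1}, and the use of level sets of $s^a-t^a$ from \cite{DPP}. Expansions around a diffuse interface are classical; see \cite{BP,PW}. Minimizers are obtained from barriers as in \cite{LWW}, where the barriers are the exact solutions of \cite{PW}. Theorem~\ref{thmon} follows the continuity method of Jerison and Monneau \cite{JM}.

We do not settle Question~1 for $x$-dependent Lagrangians when $n=2,3$, nor for the subclass $\frac12|p|^2+W(x,u)$ when $n\le7$. We do not decide the anisotropic conjecture of De Giorgi for $n=4$, and we do not identify the limits as $x_5\to\pm\infty$ in Theorem~\ref{thmon}.

Section~2 collects standard facts and estimates for 1D solutions. The supersolutions are built in Section~3. Theorems~\ref{thmin} and \ref{thB}(a) are proved in Section~4, Theorem~\ref{thmon} in Section~5, and Theorem~\ref{thB}(b) in Section~6.

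\section{Preliminaries}

In Sections 2--5, $W$ satisfies \eqref{W}, and $F\in C^1(\R^n)\cap C^\infty(\R^n\setminus\{0\})$ is an even function with $F(0)=0$ and
\begin{equation}\label{F}
\Lambda^{-1}I\le D^2F(p)\le\Lambda I,\qquad |D^kF(p)|\le C_k|p|^{2-k}\quad(k\ge3,\ p\ne0).
\end{equation}
This holds for $\frac12H^2$, by homogeneity and because $\kappa>0$. It holds for $F_\mu$ with the same $\Lambda$. We set
$$Q[u]=\dv DF(\nabla u)-W'(u),$$
and call $u$ a supersolution if $Q[u]\le0$ weakly.

For bounded $u$ and $v$ one has $Q[v]-Q[u]=\dv(A\nabla(v-u))+c\,(v-u)$, with $A$ measurable and uniformly elliptic and $c$ bounded. The linear theory in \cite[Chapter 8]{GT} and the direct method give the following facts.

\begin{enumerate}
\item[(P1)] If a supersolution touches a solution from above at an interior point of a connected domain, they coincide.
\item[(P2)] Bounded solutions satisfy interior $C^{1,\beta}$ estimates. A nonnegative directional derivative of a solution is positive or identically zero. Both facts follow by considering difference quotients.
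\item[(P3)] In balls and cylinders, bounded solutions with Lipschitz boundary data satisfy H\"older estimates up to the boundary.
\item[(P4)] For Lipschitz data with values in $[-1,1]$ there is a minimizer with values in $[-1,1]$, since truncation does not increase the energy. Limits of minimizers in $C^1_{\rm loc}$ are minimizers.
\item[(P5)] Suppose that $F(p,p^*)$ is even in a group of variables $p^*$. Then $F(p,p^*)\ge F(p,0)$. Hence a global minimizer for $F(\cdot,0)$, extended to be constant in the new variables, is a global minimizer for $F$.
\end{enumerate}

Next we describe the 1D solutions. Let $E(p)=p\cdot DF(p)-F(p)$. Since $DE(p)=D^2F(p)p$, the function $E$ increases along rays and is comparable to $|p|^2$. For $\nu\ne0$ and $|u|<1$, define $q=q(u,\nu)>0$ by $E(q\nu)=W(u)$. Let $U(\tau,\nu)$ solve
$$U'=q(U,\nu),\qquad U(0,\nu)=0,$$
where the prime denotes $\partial_\tau$. Then $U$ is odd and increasing in $\tau$, it has limits $\pm1$, and $U(\nu\cdot x,\nu)$ solves \eqref{eq}. In particular $U_0=U(\cdot,e_1-e_3)$.

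The \emph{surface tension} is the $1$-homogeneous function
$$\varphi(\nu)=\int_{-1}^1\frac{F(q\nu)+W(u)}{q}\,du .$$
The integrand is stationary with respect to $q$. Hence, with $B=D^2F(q\nu)$,
\begin{equation}\label{Dphi}
D\varphi(\nu)=\int_{-1}^1DF(q\nu)\,du,\qquad
D^2\varphi(\nu)=\int_{-1}^1q\Big(B-\frac{B\nu\otimes B\nu}{B\nu\cdot\nu}\Big)du .
\end{equation}
For $F=\frac12H^2$ we have $\varphi=c_WH$, where $c_W=\int_{-1}^1\sqrt{2W}$.

To handle the tails we write $u=\tanh\psi$, and we set
$$\omega(\psi)=1-\tanh^2\psi,\qquad U=\tanh P .$$
The function $\omega'/\omega=-2\tanh$ is bounded together with all its derivatives. By \eqref{F}, the same is then true of
\begin{equation}\label{symb}
(\psi,p)\mapsto D^2F(\omega(\psi)p)\quad\text{and}\quad(\psi,p)\mapsto\omega(\psi)^{-2}E(\omega(\psi)p),
\end{equation}
for $\psi\in\R$ and $p$ in a compact subset of $\R^n\setminus\{0\}$.

\begin{lemma}\label{lemP}
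For $\nu$ in a compact subset of $\R^n\setminus\{0\}$ we have
$$c\le P'\le C,\qquad |P''|\le C,\qquad |D_\nu P|\le C|\tau|,$$
and each derivative of $P$ in $(\tau,\nu)$ grows at most polynomially in $\tau$. Moreover, $\varphi$ is smooth away from the origin.
\end{lemma}

\begin{proof}
We have $P'=\gamma(P,\nu)$, where $\gamma=\gamma(\psi,\nu)>0$ is defined by
$$\omega^{-2}E(\omega\gamma\nu)=\frac{W(u)}{(1-u^2)^2},\qquad u=\tanh\psi,\quad\omega=\omega(\psi).$$
The right side is a smooth positive function of $u\in[-1,1]$. The left side is comparable to $\gamma^2$, and its derivative in $\gamma$ is comparable to $\gamma$. By \eqref{symb} and the implicit function theorem, $\log\gamma$ is bounded together with all its derivatives. The estimates follow by differentiating the identity $\tau=\int_0^Pd\psi/\gamma(\psi,\nu)$. Since $q=\omega\gamma$, we may also differentiate $\varphi$ under the integral any number of times.
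\end{proof}

\section{Supersolutions asymptotic to the Simons cone}

In this section $n=4$, and $F$ is the restriction to $\R^4$ of one of the integrands in Theorem~\ref{thmin}. We call a function of $(p^1,p^2)$ \emph{invariant} if it is a symmetric function of $|p^1|$ and $|p^2|$. Both $F$ and $\varphi$ are invariant. Set
$$g(x)=U_0(s-t).$$

\begin{proposition}\label{super}
There are $\lambda_0$ and smooth functions $V_\lambda$ on $\R^4$, for $\lambda\ge\lambda_0$, which are jointly continuous in $(\lambda,x)$ and satisfy:
\begin{enumerate}
\item[(a)] $V_\lambda$ is a supersolution of \eqref{eq};
\item[(b)] $V_\lambda>g$ in $\R^4$, and $V_\lambda-g\to0$ as $|x|\to\infty$;
\item[(c)] for each $R$, we have $V_\lambda>1$ in $\overline{B_R}$ if $\lambda$ is large.
\end{enumerate}
\end{proposition}

The proof is given at the end of the section.

\subsection{The displaced interface}

Let $\varphi$ be any invariant $1$-homogeneous function, smooth away from the origin. Write
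$$\varphi(p)=|p^2|\,\Phi(|p^1|/|p^2|),\qquad \Theta(v)=\Phi(v)-v\Phi'(v).$$
For a nondecreasing function $h$ and $\rho=h(s)-t$, we have
$$D\varphi(\nabla\rho)=\big(\Phi'(h')\,x^1/s,\,-\Theta(h')\,x^2/t\big).$$
Therefore
\begin{equation}\label{curv}
\dv D\varphi(\nabla\rho)=\Phi''(h')h''+\frac{\Phi'(h')}{s}-\frac{\Theta(h')}{t}.
\end{equation}
Denote by $\mathcal M[\Phi](s)$ the value of \eqref{curv} at $t=h(s)$. This is the anisotropic mean curvature of $\{t=h(s)\}$. Let
$$\Phi_*(v)=(1+v^{10})^{1/10},\qquad h_*(s)=(1+s^{3/2})^{2/3}.$$

\begin{lemma}\label{leaf}
There is a smooth function $h$ on $[0,\infty)$, equal to $1$ near $0$ and to $h_*$ on $[1,\infty)$, with $h>s$ and $0\le h'<1$, which has the following property. There are $\kappa_0,c_0>0$ such that, for every $\varphi$ as above with $\|\Phi-\Phi_*\|_{C^2([0,1])}\le\kappa_0$,
$$\mathcal M[\Phi](s)\le-c_0(1+s)^{-5/2}\quad\text{for all }s\ge0 .$$
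\end{lemma}

\begin{proof}
First take $\Phi=\Phi_*$ and $h=h_*$. Then
$$\Theta=(1+v^{10})^{-9/10},\qquad\Phi'=v^9\Theta,\qquad\Phi''=\frac{9v^8\Theta}{1+v^{10}}.$$
With $v=h'$ we have $s=v^2h$, $1-v^3=h^{-3/2}$ and $h''=(1-v^3)/(2vh)$. Substituting,
$$\mathcal M[\Phi_*]=\frac{\Theta}{h(1+v^{10})}\Big(\frac{11}{2}v^7(1-v^3)-(1-v^{17})\Big).$$
The sequence $v^{8-j}+v^{8+j}$, $j\ge0$, is increasing. Hence the mean of $1,v,\dots,v^{16}$ is at least the mean of $v^7,v^8,v^9$. That is, $v^7(1-v^3)\le\frac3{17}(1-v^{17})$. The last bracket is therefore at most $-(1-v^{17})/34\le-h^{-3/2}/34$, and
$$\mathcal M[\Phi_*]\le-\tfrac1{136}\,h^{-5/2}.$$

To smooth $h_*$ at the origin, put $h=1+\chi_0(s/s_0)(h_*-1)$. Here $\chi_0$ is smooth and nondecreasing, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. For $s\le2s_0$ we have $0\le h'\le Cs^{1/2}$ and $|h''|\le Cs^{-1/2}$, with $C$ independent of $s_0$. Thus $\mathcal M[\Phi_*]=-1+O(s_0)$ there. Fixing $s_0$ small, we obtain all the assertions for $\Phi=\Phi_*$. Note that
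\begin{equation}\label{hasym}
\begin{gathered}
c(1+s)^{-1/2}\le h-s\le C(1+s)^{-1/2},\\
1-h'\le C(1+s)^{-3/2},\qquad|h''|\le C(1+s)^{-5/2}.
\end{gathered}
\end{equation}

For a general $\varphi$, invariance gives $\Phi'(0)=0$ and $\Phi(v)=v\Phi(1/v)$. The latter implies $\Phi'(1)=\Theta(1)$. For $s\ge1$ we write
$$\mathcal M[\Phi]=\Phi''(h')h''+\frac{(\Phi'-\Theta)(h')}{s}+\Theta(h')\,\frac{h-s}{sh}.$$
From \eqref{hasym}, and since $h'=0$ near $0$, we get
$$|\mathcal M[\Phi]|\le C\|\Phi\|_{C^2([0,1])}(1+s)^{-5/2}\quad\text{for all }s\ge0 .$$
As $\mathcal M$ is linear in $\Phi$, we conclude by applying this bound to $\Phi-\Phi_*$.
\end{proof}

We now fix the constants in Theorem~\ref{thmin}. Choose $\kappa$ so that $\kappa\|\sqrt{1+v^2}\|_{C^2([0,1])}\le\kappa_0/2$. Then Lemma~\ref{leaf} applies to $H$.

As $\mu\to0$, $F_\mu\to\frac12H^2$ in $C^2_{\rm loc}$ away from the origin. For $\nu$ in a compact subset of $\R^4\setminus\{0\}$, the integrands defining $\varphi$, $D\varphi$ and $D^2\varphi$ are bounded independently of $\mu$, by \eqref{Dphi}. They converge locally uniformly for $u\in(-1,1)$. Hence the surface tension of $F_\mu$ tends to $c_WH$ in $C^2_{\rm loc}(\R^4\setminus\{0\})$. So, in both cases, Lemma~\ref{leaf} applies to $\varphi/c_W$, where from now on $\varphi$ is the surface tension of $F$.

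For $\lambda\ge1$ define
$$h_\lambda(s)=\lambda h(s/\lambda),\qquad\rho=h_\lambda(s)-t,\qquad\nu=\nabla\rho,\qquad r=(\lambda^2+|x|^2)^{1/2},$$
and $\Omega=\{h_\lambda/2<t<2h_\lambda\}$. Constants below do not depend on $\lambda$. In $\Omega$, the quantities $t$, $h_\lambda$, $\lambda+s$ and $r$ are comparable. Moreover $1\le|\nu|\le\sqrt2$ and $|D^j\nu|\le C_jr^{-j}$ there. By \eqref{hasym}, the displacement $d=h_\lambda(s)-s$ satisfies
\begin{equation}\label{d}
c\lambda^{3/2}r^{-1/2}\le d\le C\lambda^{3/2}r^{-1/2},\qquad1-h_\lambda'\le Cd/r\qquad\text{in }\Omega .
\end{equation}
Also, $0<d\le\lambda$ everywhere. Since $1/t=1/h_\lambda+\rho/(th_\lambda)$, formula \eqref{curv} gives
\begin{equation}\label{split}
\cH:=\dv D\varphi(\nu)=\cH_0+\rho\,\cH_1\qquad\text{in }\Omega,
\end{equation}
where
$$\cH_0=\lambda^{-1}\mathcal M[\Phi](s/\lambda)\le-c\,r^{-5/2},\qquad\cH_1=-\frac{\Theta(h_\lambda')}{th_\lambda}.$$

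\subsection{The diffuse interface}

\begin{lemma}\label{inner}
There is $\delta\in(0,1/4]$ such that the following holds for large $\lambda$. The set $T=\{|\rho|\le2r^\delta\}$ is contained in $\Omega$, and there is a smooth function $\psi$ on $\Omega$, depending continuously on $\lambda$, such that in $T$
\begin{gather}
|\psi-P(\rho,\nu)|+|\nabla\psi-P'(\rho,\nu)\nu|\le Cr^{-3/4},\qquad|D^2\psi|\le C,\label{in1}\\
Q[\tanh\psi]\le-c\,\omega(\psi)\,r^{-5/2}.\label{in2}
\end{gather}
\end{lemma}

\begin{proof}
The inclusion $T\subset\Omega$ follows from $r\le Ch_\lambda+|\rho|$ and $r\ge\lambda$.

\emph{Step 1: the equation for $\psi$.} Where $\nabla\psi\ne0$, we have $Q[\tanh\psi]=\omega(\psi)N(\psi,\nabla\psi,D^2\psi)$, with
$$N(\psi,p,M)=D^2F(\omega(\psi)p):\big(M-2\tanh\psi\;p\otimes p\big)-\frac{W'(\tanh\psi)}{\omega(\psi)} .$$
This expression is affine in $M$. By \eqref{symb}, its coefficients are bounded with all their derivatives when $\psi\in\R$ and $p$ lies in a compact subset of $\R^4\setminus\{0\}$. Since $W$ is even,
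\begin{equation}\label{odd}
N(-\psi,p,-M)=-N(\psi,p,M).
\end{equation}

\emph{Step 2: expansion.} Let $S^j$ be the class of smooth functions $Z(\tau,x)$ on $\R\times\Omega$ such that, for all $i$ and $l$,
$$|\partial_\tau^iD_x^lZ|\le C(1+|\tau|)^k\,r^{-j-l},$$
with $C$ and $k$ depending on $i,l$ but not on $\lambda$. We have $\cH\in S^1$ and $\cH_1\in S^2$. By Lemma~\ref{lemP}, $\Psi_0:=P(\tau,\nu(x))\in S^0$. For the rest of the proof, $P$, $U$ and $\omega$ stand for $P(\tau,\nu(x))$, $U(\tau,\nu(x))$ and $\omega(P)$.

Given $\Psi_1\in S^1$ even in $\tau$ and $\Psi_2\in S^2$ odd in $\tau$, introduce a parameter $\varepsilon$ and set
$$\Psi^\varepsilon=\Psi_0+\varepsilon\Psi_1+\varepsilon^2\Psi_2,\qquad
\cD=\nu(x)\partial_\tau+\varepsilon\nabla_x,\qquad
N^\varepsilon=N(\Psi^\varepsilon,\cD\Psi^\varepsilon,\cD^2\Psi^\varepsilon).$$
We will take $\psi(x)=\Psi^1(\rho(x),x)$. By the chain rule, $N(\psi,\nabla\psi,D^2\psi)$ is then the value of $N^1$ at $\tau=\rho(x)$.

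The arguments of $N$ are polynomials in $\varepsilon$, and the coefficient of $\varepsilon^j$ belongs to $S^j$. Since $P$ is a 1D solution, $N^0=0$. The Taylor expansion at $\varepsilon=0$ thus reads
\begin{equation}\label{taylor}
N^\varepsilon=\varepsilon(J\Psi_1+R_1)+\varepsilon^2(J\Psi_2+R_2)+\cdots .
\end{equation}
Here $J$ is the linearization at $P$ of the 1D operator. The term $R_1\in S^1$ is the coefficient of $\varepsilon$ when $\Psi_1=\Psi_2=0$, and $R_2\in S^2$ is the coefficient of $\varepsilon^2$ when $\Psi_2=0$.

Under $(\tau,\varepsilon)\mapsto(-\tau,-\varepsilon)$, the functions $\Psi^\varepsilon$ and $\cD^2\Psi^\varepsilon$ change sign, while $\cD\Psi^\varepsilon$ is unchanged. By \eqref{odd}, $N^\varepsilon$ changes sign. Hence $R_1$ is even in $\tau$ and $R_2$ is odd in $\tau$.

\emph{Step 3: the linear problem.} Let $a=D^2F(U'\nu)\nu\cdot\nu$. Then $\omega JZ=(a(\omega Z)')'-W''(U)\,\omega Z$, and $JP'=0$. Since $\omega P'=U'$, it follows that
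$$J(P'\zeta)=\frac{(aU'^2\zeta')'}{\omega U'} .$$
Suppose that $R\in S^j$ satisfies $\int_\R R\,\omega U'\,d\tau=0$ for every $x$. Then $Z=P'\zeta$ solves $JZ=R$ if we take $\zeta(0)=0$ and
$$\zeta'=-\frac1{aU'^2}\int_\tau^\infty R\,\omega U'=\frac1{aU'^2}\int_{-\infty}^\tau R\,\omega U' .$$
If $R$ is even or odd in $\tau$, so is $Z$.

We claim that $Z\in S^j$. The functions $a^{\pm1}$, $(P')^{\pm1}$ and $\log\omega$ belong to $S^0$. In addition, $\omega|_\sigma\le Ce^{-c|\sigma-\tau|}\,\omega|_\tau$ when $\sigma\ge\tau\ge0$ or $\sigma\le\tau\le0$. The claim follows by differentiating the first formula for $\tau\ge0$ and the second for $\tau\le0$.

\emph{Step 4: the correctors.} By definition, $\omega R_1$ is the coefficient of $\varepsilon$ in $\cD\cdot DF(\cD U)-W'(U)$. That is,
$$\omega R_1=\dv_xDF(U'\nu)+\partial_\tau\big(D^2F(U'\nu)\nu\cdot\nabla_xU\big).$$
Multiply by $U'$ and integrate in $\tau$. After two integrations by parts, the second term gives
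$$-\int_\R\partial_\tau\big(DF(U'\nu)\big)\cdot\nabla_xU\,d\tau=\int_\R DF(U'\nu)\cdot\nabla_xU'\,d\tau .$$
Therefore, by \eqref{Dphi},
$$\int_\R R_1\,\omega U'\,d\tau=\dv_x\int_\R DF(U'\nu)\,U'\,d\tau=\dv D\varphi(\nu)=\cH .$$
Also $\int_\R\omega U'\,d\tau=\int_{-1}^1(1-u^2)\,du=4/3$. Step 3 thus provides an even $\Psi_1\in S^1$ with
$$J\Psi_1+R_1=\tfrac34\cH .$$
This choice determines $R_2$. Odd functions satisfy the orthogonality condition automatically, so there is an odd $\Psi_2\in S^2$ with
$$J\Psi_2+R_2=-\tfrac34\,\tau\,\cH_1 .$$
Both correctors are given by explicit integrals and depend continuously on $\lambda$.

\emph{Step 5: conclusion.} For $0\le\varepsilon\le1$ we have $|\cD\Psi^\varepsilon-P'\nu|\le C(1+|\tau|)^kr^{-1}$. Where this bound is small, $\cD\Psi^\varepsilon$ stays in a fixed compact subset of $\R^4\setminus\{0\}$, and so $|\partial_\varepsilon^3N^\varepsilon|\le C(1+|\tau|)^kr^{-3}$. Fix $k\ge1$ valid for these two estimates and for the derivatives of $\Psi_0,\Psi_1,\Psi_2$ up to order two, and let $\delta=1/(4k)$. Then \eqref{in1} holds in $T$. By \eqref{taylor} at $\varepsilon=1$ and \eqref{split},
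$$N(\psi,\nabla\psi,D^2\psi)=\tfrac34(\cH-\rho\,\cH_1)+O(r^{-11/4})=\tfrac34\cH_0+O(r^{-11/4})\quad\text{in }T.$$
Since $\cH_0\le-cr^{-5/2}$ and $r\ge\lambda$, this gives \eqref{in2} for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{super}]
Let $\chi\in C_c^\infty(-2,2)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Define
$$V^0=\chi(\rho/r^\delta)\tanh\psi+\big(1-\chi(\rho/r^\delta)\big)\operatorname{sign}\rho,\qquad V_\lambda=V^0+r^{-3}.$$
These functions are smooth in $x$ and jointly continuous in $(\lambda,x)$. Property (c) holds because $\rho\ge\lambda-R>2r^\delta$ in $\overline{B_R}$ for large $\lambda$.

To prove (a), set $D^2F(0):=I$. Then $Q[V_\lambda]=D^2F(\nabla V_\lambda):D^2V_\lambda-W'(V_\lambda)$ almost everywhere, since $DF$ is Lipschitz and $D^2V_\lambda=0$ a.e.\ on $\{\nabla V_\lambda=0\}$. The first two derivatives of $r^{-3}$ are $O(r^{-4})$.

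Suppose first that $|\rho|\le r^\delta$, and write $\omega=\omega(\psi)$. By \eqref{in1}, $|\nabla V^0|\ge c\,\omega$ and $|D^2V^0|\le C\omega$. By \eqref{F}, $|D^2F(p+\tilde p)-D^2F(p)|\le C|\tilde p|/|p|$ for all $p\neq0$ and all $\tilde p$. Hence
$$\big|D^2F(\nabla V_\lambda):D^2V_\lambda-D^2F(\nabla V^0):D^2V^0\big|\le Cr^{-4}.$$
Since $1-|V^0|\le\omega$ and $W''(\pm1)>0$, we also have $W'(V_\lambda)-W'(V^0)\ge(c-C\omega)r^{-3}$. Together with \eqref{in2}, this gives, for large $\lambda$,
$$Q[V_\lambda]\le-c\,\omega r^{-5/2}+C\omega r^{-3}-c\,r^{-3}+Cr^{-4}<0 .$$

Now suppose that $|\rho|\ge r^\delta$. By \eqref{in1} and Lemma~\ref{lemP}, the function $V^0-\operatorname{sign}\rho$ and its first two derivatives are $O(e^{-cr^\delta})$. Thus $Q[V_\lambda]\le Cr^{-4}-c\,r^{-3}<0$. This proves (a).

We turn to (b). Where $|\rho|\le r^\delta$, let $\nu_0=(x^1/s,-x^2/t)$, with any unit vector in place of $x^1/s$ if $s=0$. By invariance, $g=\tanh P(\rho-d,\nu_0)$. Since $|\nu-\nu_0|=1-h_\lambda'$, Lemma~\ref{lemP}, \eqref{d} and \eqref{in1} yield
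$$\psi-P(\rho-d,\nu_0)\ge c\,d-Cr^{\delta-1}d-Cr^{-3/4}>0$$
for large $\lambda$. They also show that this difference is at most $Cd+Cr^{-3/4}$, which tends to $0$ as $|x|\to\infty$.

Where $\rho\ge r^\delta$, we have $V_\lambda>1>g$. Where $\rho\le-r^\delta$, we have $s-t\le-r^\delta$, and so
$$g\le-1+Ce^{-cr^\delta}<-1+r^{-3}\le V_\lambda .$$
In these last two regions $V_\lambda$ and $g$ have the same limit $\pm1$ at infinity, because $|s-t-\rho|\le\lambda$.
\end{proof}

\section{Global minimizers in dimension $4$}

We keep the notation of Section~3 and set
$$V^+=V_{\lambda_0},\qquad V^-(x^1,x^2)=-V_{\lambda_0}(x^2,x^1).$$
Since $g(x^2,x^1)=-g(x^1,x^2)$, both $V^+-g$ and $V^--g$ tend to $0$ at infinity.

\begin{lemma}\label{trap}
Let $u\in C(\overline{B_R})$ solve \eqref{eq} in $B_R\subset\R^4$, with $|u|\le1$ and $u=g$ on $\partial B_R$. Then $V^-<u<V^+$ in $\overline{B_R}$.
\end{lemma}

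\begin{proof}
For large $\lambda$ we have $V_\lambda>u$ in $\overline{B_R}$. If this fails for some $\lambda\ge\lambda_0$, take the largest such $\lambda$. Then $V_\lambda\ge u$, with equality at some point. This point is interior, because $V_\lambda>g$. By (P1), $V_\lambda\equiv u$, which is false on $\partial B_R$. Hence $u<V^+$. The lower bound follows by applying this to the solution $-u(x^2,x^1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmin}]
By (P5), it suffices to work in $\R^4$. Let $u_R$ be a minimizer in $B_R$ with boundary values $g$ and $|u_R|\le1$. By (P2) and (P4), a subsequence converges as $R\to\infty$ to a global minimizer $u$. Lemma~\ref{trap} gives $V^-\le u\le V^+$, which proves \eqref{asym}. By (P1), $|u|<1$.

Let $k=(k^1,k^2)\in\R^4\setminus\{0\}$, and choose unit vectors $e,e'\in\R^2$ with $b:=e\cdot k^1-e'\cdot k^2>0$. By \eqref{asym}, along the line $x=\sigma(e,e')$ we have
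\begin{equation}\label{cross}
u(x+k)-u(x)\to\pm U_0(b)\quad\text{as }\sigma\to\pm\infty .
\end{equation}
A 1D function is invariant under some nonzero translation. Hence $u$ is not 1D.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}(a)]
Apply Theorem~\ref{thmin} with $W=1+\cos\pi u$ and $F=F_\mu$. Then $u/2$ is a bounded global minimizer of the Lagrangian $F_\mu(2p)+1+\cos2\pi u$. This Lagrangian is smooth, $1$-periodic in $u$, and satisfies \eqref{Moser}. By \eqref{cross}, $u(\cdot+e_1)-u$ changes sign.
\end{proof}

\section{Monotone solutions in dimension $5$}

By (P5), it suffices to prove Theorem~\ref{thmon} for $n=5$. We write $x=(x',y)$, with $x'=(x^1,x^2)\in\R^4$ and $y=x_5$. Let $m=U(1,e_5)>0$.

For $b>0$, let $\zeta(y)$ be the odd increasing solution of $E(\zeta'e_5)=W(\zeta)+b$. It solves \eqref{eq} and reaches the value $1$ at some $y=\ell$, with $\ell\to\infty$ as $b\to0$. We only consider $\ell>1$, and then $\zeta(1)\ge m$. In the cylinder $\mathcal C=B_R\times(-\ell,\ell)$ we use the boundary data
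$$g_\theta=(1-\theta)\zeta(y)+\theta\Big(\frac y\ell+\Big(1-\frac{|y|}\ell\Big)g(x')\Big),\qquad0\le\theta\le1 .$$
They are Lipschitz, strictly increasing in $y$, and equal to $\pm1$ at $y=\pm\ell$.

\begin{lemma}\label{slide}
Equation \eqref{eq} has a unique solution $u_{R,\ell,\theta}\in C(\overline{\mathcal C})$ with values in $[-1,1]$ and boundary data $g_\theta$. It is a minimizer, it is increasing in $y$, and it depends continuously on $\theta$. It has the symmetries
\begin{equation}\label{sym}
u(-x',y)=u(x',y),\qquad u(x^2,x^1,-y)=-u(x^1,x^2,y).
\end{equation}
\end{lemma}

\begin{proof}
A minimizer exists by (P4). We use the sliding method \cite{BN}. Let $u_1$ and $u_2$ be two solutions. By (P1), $|u_i|<1$ where $|y|<\ell$. For $0<\sigma<2\ell$, consider
$$w_\sigma=u_1(x',y+\sigma)-u_2(x',y)\quad\text{in }\overline{B_R}\times[-\ell,\ell-\sigma].$$
This function is positive on the boundary of that set, and it is positive everywhere when $\sigma$ is close to $2\ell$. By (P1), it remains positive as $\sigma$ decreases to $0$. This gives monotonicity and uniqueness. The symmetries follow from uniqueness, and the continuity in $\theta$ from uniqueness and (P3).
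\end{proof}

\begin{proof}[Proof of Theorem \ref{thmon}]
First take $\theta=1$ and fix $R$. Along a sequence $\ell\to\infty$, the solutions $u_{R,\ell,1}$ converge locally uniformly in $\overline{B_R}\times\R$ to a solution $u_R$. It is nondecreasing in $y$ and equals $g(x')$ on $\partial B_R\times\R$. By (P2) and (P3), its limits as $y\to\pm\infty$ are solutions in $B_R\subset\R^4$, continuous up to the boundary and equal to $g$ there. By Lemma~\ref{trap} and monotonicity,
$$V^-(x')\le u_R(x',y)\le V^+(x').$$
Along a sequence $R\to\infty$, $u_R$ converges to a global minimizer $u_\infty$. It is nondecreasing in $y$ and satisfies the same bounds and \eqref{sym}. In particular $u_\infty(0,0)=0$.

\medskip
{\sc Case 1.} $u_\infty(0,1)>0$. Then $\partial_yu_\infty>0$ by (P2). The function $u_\infty(\cdot,0)$ satisfies \eqref{asym}, so it is not 1D. We take $u=u_\infty$.

\medskip
{\sc Case 2.} $u_\infty(0,1)=0$. For each large $R$ in the sequence we can choose $\ell\ge R$ with $u_{R,\ell,1}(0,1)<m/2$. On the other hand $u_{R,\ell,0}=\zeta$, so $u_{R,\ell,0}(0,1)\ge m$. By continuity, there is $\theta$ with $u_{R,\ell,\theta}(0,1)=m/2$.

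Let $R\to\infty$. A subsequence of these solutions converges to a global minimizer $u$ which is nondecreasing in $y$ and satisfies \eqref{sym} and
$$u(0,0)=0,\qquad u(0,1)=m/2 .$$
By (P2), $\partial_yu>0$. Suppose that $u$ is 1D. Since $u$ is even in $x'$, the vector $\nabla u(0)\ne0$ is parallel to $e_5$. Hence $u$ depends only on $y$. Its limit at $+\infty$ is a zero of $W'$ in $(0,1]$, so it equals $1$. The first integral of the equation then gives $u=U(y,e_5)$. Thus $u(0,1)=m$, a contradiction.

\medskip
In both cases $|u|<1$ by (P1). Finally, $u$ is smooth by Schauder theory, because $\nabla u$ never vanishes.
\end{proof}

\section{Absence of self-intersections}

We extend to general autonomous Lagrangians the second statement of Theorem~\ref{known2}, using the sliding method and the Liouville argument of \cite{BCN,GG,AC}.

\begin{proof}[Proof of Theorem \ref{thB}(b)]
The oscillation of $u$ on unit balls is bounded. By \eqref{Moser} and standard regularity theory \cite{LU,M}, $u$ is smooth and $\nabla u$ is bounded in $C^{1,\beta}(\R^n)$. The strong maximum principle applies to differences of such solutions.

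\medskip
{\sc Case 1.} $\alpha\ne0$. Let $a\in\R^n$ and $j\in\Z$ satisfy $\alpha\cdot a+j>0$. For $\sigma\ge0$ set
$$w_\sigma=u(\cdot+a+\sigma\alpha)+j-u .$$
The number $\inf w_\sigma$ depends continuously on $\sigma$ and is positive for large $\sigma$. Suppose that it vanishes for some $\sigma\ge0$. Translate $u$ along a minimizing sequence, subtract suitable integers, and pass to the limit. By the strong maximum principle, we obtain a solution $\bar u$ with $\bar u(\cdot+a+\sigma\alpha)+j\equiv\bar u$. This is impossible, since $\bar u-\alpha\cdot x$ is bounded and $\alpha\cdot(a+\sigma\alpha)+j>0$.

Hence $w_0>0$. By continuity in $a$, we get $u(\cdot+a)+j\ge u$ whenever $\alpha\cdot a+j\ge0$. Replacing $(a,j)$ by $(-a,-j)$ gives the opposite inequality whenever $\alpha\cdot a+j\le0$.

\medskip
{\sc Case 2.} $\alpha=0$ and $n\le3$. The expression $L_p(u,0)\cdot\nabla u$ is a divergence. Subtracting it and a constant from $L$, we may assume that $L_p(\cdot,0)=0$ and that $\min L(\cdot,0)=L(c,0)=0$ for some $c$. Then $L(u,p)\ge L(u,0)+|p|^2/(2\Lambda)$. Comparing $u$ in $B_R$ with a function equal to $c$ in $B_{R-1}$, we obtain
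\begin{equation}\label{growth}
\int_{B_R}\big(|\nabla u|^2+L(u,0)\big)\,dx\le CR^{n-1}\le CR^2\qquad(R\ge2).
\end{equation}

The second variation at $u$ is nonnegative. Hence the linearized equation
$$\dv(A\nabla\phi)+\big(\dv[L_{pu}(u,\nabla u)]-L_{uu}(u,\nabla u)\big)\phi=0,\qquad A=L_{pp}(u,\nabla u),$$
has a positive solution $\phi$ in $\R^n$. Each $\partial_iu$ solves the same equation, so $f=\partial_iu/\phi$ satisfies $\dv(\phi^2A\nabla f)=0$. Testing with $f\xi^2$ gives
$$\int\phi^2|\nabla f|^2\xi^2\le C\int|\nabla u|^2|\nabla\xi|^2 .$$
Let $\xi$ be the logarithmic cut-off between the radii $R$ and $R^2$. By \eqref{growth}, the right side is $O(1/\log R)$, and so $f$ is constant. Therefore either $u$ is constant, and we are done, or $u=v(e\cdot x)$ with $v'>0$.

In the latter case, \eqref{growth} forces $L(v(\pm\infty),0)=0$. The first integral of the equation is then
$$v'e\cdot L_p(v,v'e)-L(v,v'e)=0 .$$
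At a point where $v\in c+\Z$, the left side would be at least $|v'e|^2/(2\Lambda)>0$ by convexity. So the range of $v$ lies in an open interval of length $1$. Consequently $u(\cdot+k)+j-u$ has the sign of $j$ if $j\ne0$. If $j=0$, it does not change sign because $v$ is monotone.
\end{proof}

\end{document}
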